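\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{plain}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Sch}{\mathrm{Sch}}
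\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\cat}{\mathrm{Cat}_\infty}
\newcommand{\PrL}{\mathrm{Pr}^{L}_{\mathrm{st}}}

\title{Automatic Properness in Six-Functor Formalisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that if a six-functor formalism on schemes satisfies localisation and the projective line is connected in it, then every proper morphism is cohomologically proper. For such formalisms the hypotheses of Scholze's uniqueness conjecture, proved by Dauser and Kuijper, are therefore redundant: exceptional direct images are unique whenever they exist. We also show that localisation and the invertibility of the Lefschetz object imply smooth base change and homotopy invariance. We deduce that the stable motivic homotopy category is freely generated by schemes and their open and closed immersions, subject only to the scissors relation and the invertibility of the affine line. Finally, we disprove a uniqueness conjecture of Dauser and Kuijper for general geometric set-ups.
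\end{abstract}

\tableofcontents

\section{Introduction}

The compactly supported \'etale cohomology of a variety is defined by choosing a compactification. One extends by zero along the open immersion and then takes the ordinary direct image along the proper morphism. Liu--Zheng \cite{LZ} and Mann \cite{Man} turned this recipe into a general construction of six-functor formalisms, that is, of lax symmetric monoidal functors
\[
\D:\Corr(\C,E)\to\cat
\]
whose operations $f^*$, $f_!$ and $\otimes$ have right adjoints. Its input is the functor $\D^*:\C^\op\to\mathrm{CAlg}(\cat)$ which records $f^*$ and $\otimes$.

The definition of a six-functor formalism does not mention proper morphisms. It asks only for functors $f_!$ that satisfy base change and the projection formula coherently. A formalism on schemes is called \emph{Nagata} if, in addition, open immersions are cohomologically \'etale and proper morphisms are cohomologically proper. Dauser and Kuijper \cite{DK} proved Scholze's conjecture that a Nagata formalism is determined by $\D^*$. Their hypothesis already prescribes each functor $f_!$, and their theorem shows that the coherences follow. This leaves the following question open.

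\begin{question}
Do the axioms of a six-functor formalism force $f_!\cong f_*$ for proper morphisms of schemes? Which other standard theorems do they force?
\end{question}

We find that the localisation sequence for an open subscheme and its closed complement forces nearly all of them.

\subsection{Properness and uniqueness}

We work with schemes of finite type over a noetherian scheme $S$ of finite dimension, and with stable $\infty$-categories $\D(X)$. Both of the following conditions concern $\D^*$ alone.

\begin{definition}\label{def:local}
We call $\D^*$, or $\D$, \emph{local} if for every closed immersion $i:Z\to X$ with open complement $j:U\to X$, the functors $i_*$ and $j_*$ are fully faithful, $j^*i_*=0$, and $i^*$, $j^*$ are jointly conservative.

We call it \emph{connected} if, for $p:\PP^1_S\to S$, some tensor power of the difference $0^*-\infty^*:p_*1\to 1$ is zero.
\end{definition}

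Connectedness is weaker than $\A^1$-invariance. It holds for \'etale and Betti sheaves and for motivic spectra. It also holds for \'etale $\mathbb F_p$-sheaves in characteristic $p$, which satisfy neither homotopy invariance nor smooth base change.

\begin{theorem}[Theorems \ref{thm:proper} and \ref{thm:unique}]\label{intro:A}
Every local connected six-functor formalism is Nagata, and so arises from the Liu--Zheng construction. For local connected $\D^*$, the anima of \emph{all} six-functor formalisms extending $\D^*$ is empty or contractible. It is non-empty exactly when, for every proper $f$, the functor $f_*$ has a right adjoint and satisfies base change and the projection formula.
\end{theorem}

The proof imitates the argument that projective space is compact because it is the image of a sphere. The localisation sequence at the vertex of a cone gives a compactly supported class on the punctured cone. Connectedness lets us turn it into a compactly supported unit on the base of the cone.

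\subsection{Relation to the Grothendieck ring of varieties}

Let $\pi:\A^1_S\to S$ be the projection, and let $\LL=\pi_!1$ be the \emph{Lefschetz object}.

\begin{theorem}[Theorem \ref{thm:motivic} and Corollary \ref{cor:initial}]\label{intro:B}
A local six-functor formalism in which $\LL$ is invertible is Nagata and satisfies smooth base change, $\A^1$-invariance and Tate stability. The formalism $\SH$ of motivic spectra is initial among presentable formalisms of this kind.
\end{theorem}

The hypotheses single out no morphisms other than immersions. This leads to a presentation of $\SH$ in which no other morphisms occur. Let $\Imm(S)$ be the category of separated $S$-schemes of finite type in which a morphism $Y\to Y'$ is an isomorphism from a closed subscheme of $Y$ to an open subscheme of $Y'$.

\begin{theorem}[Theorem \ref{thm:scissors} and Corollary \ref{cor:universal}]\label{intro:C}
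The functor $\Imm(S)\to\SH(S)$ sending $f:Y\to S$ to $f_!1$ is the initial symmetric monoidal functor $\Gamma$ to a stable presentably symmetric monoidal $\infty$-category such that
\begin{enumerate}
\item $\Gamma(\emptyset)=0$, and $\Gamma(Y\setminus Z)\to\Gamma(Y)\to\Gamma(Z)$ is a cofibre sequence for every closed subscheme $Z\subseteq Y$;
\item $\Gamma(\A^1)$ is invertible.
\end{enumerate}
\end{theorem}

These are the generators and relations of the ring $K_0(\mathrm{Var}_S)[\LL^{-1}]$, imposed one categorical level higher. Pullback along proper morphisms, Nisnevich descent and $\A^1$-homotopies are all consequences. Neither resolution of singularities nor the inversion of primes is needed.

\subsection{Other approaches}

The uniqueness results of \cite{Kui} and \cite{DK}, and the $(\infty,2)$-categorical universal property of Cnossen--Lenz--Linskens \cite{CLL}, take the behaviour of proper morphisms as a hypothesis. We use \cite{DK} to pass from automatic properness to uniqueness.

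Ayoub \cite{Ayo}, following Voevodsky, derives proper base change from localisation, smooth base change, homotopy invariance and stability; see also \cite{CD}. Theorem \ref{intro:B} is a converse. The universal properties of $\SH$ due to Robalo \cite{Rob} and Drew--Gallauer \cite{DG} impose homotopy invariance, and we rely on the second of them. The description by ring stacks of Scholze \cite[Lectures X and XI]{Sch} and Aoki \cite{Aok} assumes that the affine line is cohomologically smooth and homologically trivial. Here these two properties are conclusions. Our passage from the affine line to all smooth morphisms is modelled on theirs. It uses the criterion for Poincar\'e duality of \cite{Sch} and \cite{Zav}.

Categories built from open and closed immersions underlie the $K$-theory of varieties of Campbell and Zakharevich \cite{CZ}. Our cone argument has a precursor in Rost's derivation of reciprocity for curves from the identity $d\circ d=0$ on a surface \cite[\S2]{Ros}.

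\subsection{Outlook}

In Section \ref{sec:outlook} we show that automatic properness fails if either hypothesis is dropped. We also show that \cite[Conjecture 5.2]{DK}, which predicts a uniqueness statement for arbitrary geometric set-ups, is false as stated. Our results do not cover formalisms of coherent type on derived schemes, which are not local.

\subsection{Notation}

Let $\Sch_S$ be the category of $S$-schemes of finite type. Let $\Corr$ be its symmetric monoidal $\infty$-category of correspondences with separated forward leg. A \emph{three-functor formalism} is a lax symmetric monoidal functor $\D:\Corr\to\cat$, in a large enough universe. It is a \emph{six-functor formalism} if every $\D(X)$ is stable and all $f^*$, $f_!$ and $M\otimes-$ have right adjoints. A \emph{presentable} formalism is a lax symmetric monoidal functor to $\PrL$; morphisms of presentable formalisms preserve colimits.

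Objects and morphisms pulled back from $S$ often keep their names. Equations between morphisms of $\D(X)$ are meant in the homotopy category.

\section{Open and closed immersions}\label{sec:imm}

We first show that localisation determines $f_!$ for immersions. We then organise the resulting maps into a single functor. This reduces many later compatibilities to identities between subschemes.

\begin{definition}
A functor $\D:\Corr\to\cat$ is \emph{adapted} if, for all open immersions $j$ and closed immersions $i$, the base change isomorphisms $\id\cong j^*j_!$ and $i^*i_!\cong\id$ are the unit of an adjunction $j_!\dashv j^*$ and the counit of an adjunction $i^*\dashv i_!$.
\end{definition}

For a six-functor formalism, this says that open immersions are cohomologically \'etale and closed immersions are cohomologically proper.

\begin{lemma}\label{lem:local}
A six-functor formalism $\D$ is local if and only if $\D(\emptyset)=0$ and there is a cofibre sequence $j_!1\to1\to i_!1$ for every complementary pair $(i,j)$. In this case $\D$ is adapted.
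\end{lemma}

\begin{proof}
Suppose that $\D$ is local. Taking $X=\emptyset$ gives $\D(\emptyset)=0$, so $i^*j_!=0$ and $j^*i_!=0$ by base change. By joint conservativity, every object killed by $j^*$ lies in the image of $i_*$. This applies to $i_!B$, so
\[
\Map(M,i_!B)\simeq\Map(i^*M,i^*i_!B).
\]
It also applies to the fibre of $M\to j_*j^*M$. Since $i^*j_!A=0$, we obtain
\[
\Map(j_!A,M)\simeq\Map(j^*j_!A,j^*M).
\]
Thus $\D$ is adapted. The cofibre of the counit $j_!1\to1$ is killed by $j^*$ and restricts to $1$ on $Z$, so it is $i_!1$.

Conversely, suppose that $\D(\emptyset)=0$ and that the sequences exist. Then $j_!1\to1$ becomes invertible after $j^*$. Hence $j_!j^*=j_!1\otimes-$ is a colocalisation of $\D(X)$. As $j^*j_!\cong\id$, the functors $j_!$ and $j^*$ identify its image with $\D(U)$. So $j^*$ has a fully faithful left adjoint, and therefore $j_*$ is fully faithful. In the same way $i_!$ is a fully faithful right adjoint of $i^*$, and $j^*i_!=0$. Tensoring the cofibre sequence with any object gives joint conservativity.
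\end{proof}

\begin{definition}
For $X\in\Sch_S$, let $\Imm(X)$ be the category of separated $X$-schemes of finite type. Its morphisms are isomorphism classes of spans $Y\leftarrow W\to Y'$ over $X$ in which the left leg is a closed immersion and the right leg is an open immersion.
\end{definition}

Pullback, composition of structure maps and products make the categories of separated $X$-schemes into a three-functor formalism. These operations preserve both kinds of immersions and their fibre products. Passing to spans, we see that $\Imm$ is a three-functor formalism too.

Every morphism of $\Imm(X)$ is uniquely a \emph{restriction} to a closed subscheme followed by an open immersion. These two classes therefore form a factorisation system.

For an $\infty$-category $\mathcal E$, let $\mathrm{Sq}(\mathcal E)$ be the bisimplicial anima with $\mathrm{Sq}(\mathcal E)_{m,n}=\Map([m]\times[n],\mathcal E)$. If $\mathcal E$ has a factorisation system, let $\mathrm{Fact}(\mathcal E)\subseteq\mathrm{Sq}(\mathcal E)$ consist of the diagrams whose two directions lie in the two respective classes. We use the gluing theorem \cite[Theorem E]{Fis}, which goes back to \cite{LZ} for categories of spans. It states that for every $\infty$-category $\mathcal E'$ the natural map
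\begin{equation}\label{eq:glue}
\Map(\mathcal E,\mathcal E')\to\Map(\mathrm{Fact}(\mathcal E),\mathrm{Sq}(\mathcal E'))
\end{equation}
is an equivalence.

\begin{proposition}\label{prop:imm}
If a three-functor formalism $\D$ is adapted, then the anima of morphisms of three-functor formalisms $\Imm\to\D$ is contractible.
\end{proposition}

\begin{proof}
Put $h_X=\Map_\Corr(X,-)$. Then $h_S$ is the unit for Day convolution, and $h_S(X)$ is the core of $\Imm(X)$. We first prove that, for every adapted \emph{functor} $\D$, the restriction map
\begin{equation}\label{eq:free}
\Map(\Imm,\D)\to\Map(h_S,\D)=\D(S)^\simeq
\end{equation}
of mapping anima in $\Fun(\Corr,\cat)$ is an equivalence.

\emph{Step 1: flags.} An $(m,n)$-flag in $Y$ consists of closed subschemes $Y=Z_0\supseteq\dots\supseteq Z_m$ and open subschemes $U_0\subseteq\dots\subseteq U_n=Y$. Flags form a presheaf of sets $F_{m,n}$ on $\Sch_S$. Let $F'_{m,n}$ be the subpresheaf of flags in which two consecutive $Z_a$ or two consecutive $U_b$ coincide.

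Put $G=\mathrm{Fact}(\Imm)$. Sending a flag to the diagram $(a,b)\mapsto Z_a\cap U_b$ identifies $G_{m,n}(X)$ with the groupoid of separated $X$-schemes equipped with a flag. Left Kan extension along $\iota:\Sch_S^\op\to\Corr$ is given by
\[
(\iota_!F)(X)=\operatorname*{colim}_{Y\in h_S(X)}F(Y),
\]
because the spans with invertible backward leg are cofinal in the relevant comma category. Hence $G_{m,n}=\iota_!F_{m,n}$. The degeneracies of $G$ come from the injections of presheaves that repeat a term of the flag. So the latching object of $G$ at $(m,n)$ is $\iota_!F'_{m,n}$.

\emph{Step 2: skeleta.} By \eqref{eq:glue}, $\Map(\Imm,\D)\simeq\Map(G,\mathrm{Sq}(\D))$. We filter $G$ by skeleta, starting from $G_{0,0}=h_S$. Fix $(m,n)$ with $m+n\geq1$, and a map defined in total degrees less than $m+n$. It suffices to show that the anima of its extensions to bidegree $(m,n)$ is contractible.

Let $M\in\D(S)$ classify the given map in bidegree $(0,0)$. By Step 1 and adjunction, the given map attaches to every flag in $Y$, naturally, a diagram $\partial(\Delta^m\times\Delta^n)\to\D(Y)$. For flags in $F'_{m,n}$ it also specifies an extension to $\Delta^m\times\Delta^n$. Let $\Phi(Y,Z_\bullet,U_\bullet)$ be the anima of all extensions of this diagram. The anima we have to compute is a fibre of
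\begin{equation}\label{eq:lim}
\lim_{F_{m,n}}\Phi\to\lim_{F'_{m,n}}\Phi,
\end{equation}
where the limits are taken over the opposites of the categories of elements.

\emph{Step 3: the extensions only depend on $Y_0=U_0\cap Z_m$.} We obtain $\Delta^m\times\Delta^n$ from its boundary by attaching simplices with first vertex $(0,0)$ and last vertex $(m,n)$. A filler of $\partial\Delta^k$ in an $\infty$-category is a filler of a $(k-2)$-sphere in the mapping anima from the first vertex to the last. In our diagram this mapping anima is
\[
\Map_{\D(Y)}\big((U_0\to Y)_!M,\ (Z_m\to Y)_!M\big).
\]
Since $\D$ is adapted, pulling back first to $U_0$ and then to $Y_0$ does not change it. Hence pullback identifies $\Phi(Y,Z_\bullet,U_\bullet)$ with the value of $\Phi$ on the constant flag in $Y_0$.

A morphism $T\to Y$ pulls the flag back to the constant flag exactly when it factors through $Y_0$. So the constant flags form a coreflective subcategory of both categories of elements, and $\Phi$ factors through the coreflection. Both limits in \eqref{eq:lim} are therefore the limit over constant flags. Thus \eqref{eq:lim} is an equivalence, and so is \eqref{eq:free}.

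\emph{Step 4: monoidal structures.} The functors $K=h_X\times[k]$ generate $\Fun(\Corr,\cat)$ under colimits. So the localisation at all maps $K\otimes(h_S\to\Imm)$ is compatible with Day convolution. It sends $\Imm$ to the unit. An adapted $\D$ is local for it, by \eqref{eq:free} applied to the internal hom $\Fun([k],\D(X\times-))$, which is again adapted. Three-functor formalisms are the commutative algebras for Day convolution, and the unit is the initial commutative algebra in the localisation. The claim follows from \cite[Proposition 2.2.1.9]{HA}.
\end{proof}

For the rest of this section, $\D$ is a local six-functor formalism.

\begin{notation}
We write $[Y]\in\D(X)$ for the image of $f:Y\to X$ under the morphism $\Imm\to\D$. Thus $[Y]=f_!1$, and $[-]$ commutes with pullbacks, exceptional direct images and tensor products.
\end{notation}

For a closed immersion $i:Z\to X$, the restriction $[Y]\to[Y_Z]=i_!i^*[Y]$ is the unit of the adjunction, because it becomes the identity after $i^*$. In the same way, open immersions give counits.

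\begin{lemma}\label{lem:scissors}
Let $Z\subseteq Y$ be closed with complement $U$. The square in $\Imm(X)$ formed by $U\to Y\to Z$ and $U\to\emptyset\to Z$ gives a cofibre sequence $[U]\to[Y]\to[Z]$ in $\D(X)$.
\end{lemma}

\begin{proof}
Exceptional direct images are exact, so we may assume that $X=Y$. The claim is clear after pullback to $U$ and to $Z$, and these pullbacks are jointly conservative.
\end{proof}

Let $f:X\to Y$ be separated, with diagonal $\Delta$ and projections $p_1,p_2:X\times_YX\to X$. As $\Delta$ is a closed immersion, there is a natural transformation
\[
\ev_f:f^*f_!\cong p_{2!}p_1^*\to p_{2!}\Delta_!\Delta^*p_1^*\cong\id.
\]
On an object $[T]\in\D(X)$, it is the restriction $[T\times_YX]\to[T]$ to the graph of $T\to X$.

Let $\nu_f:f_!\to f_*$ be its adjoint. The morphism $f$ is cohomologically proper if and only if $\nu_f$ is invertible, and it suffices to check this on $1$ \cite[Proposition 6.11]{Sch}. Such morphisms are stable under base change, and their direct images satisfy base change. The diagonal of a composite $fg$ factors through the diagonal of $g$. It follows that $\nu_{fg}$ is the composite $f_!g_!\to f_*g_!\to f_*g_*$.

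We recall two standard criteria; compare \cite[Lectures V and VI]{Sch}, \cite{Zav} and \cite[\S4]{HM}.

\begin{lemma}\label{lem:criteria}
Let $f:X\to Y$ be separated.
\begin{enumerate}
\item If there is a map $u:1\to f_!1$ with $\ev_f\circ f^*u=\id$, then $f$ is cohomologically proper.
\item Let $W\in\D(Y)$ be invertible, and let $t:f_!1\to W$ and $\gamma:\Delta_!f^*W\to1$ be maps such that
\[
f^*W\xrightarrow{p_{a!}\gamma}p_{a!}1\cong f^*f_!1\xrightarrow{f^*t}f^*W
\]
is invertible for $a=1,2$. Then $f_\sharp=W^{-1}\otimes f_!$ is left adjoint to $f^*$, with counit induced by $t$. It satisfies base change and the projection formula, and it commutes with every morphism of formalisms out of $\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), take $u\otimes-$ as unit and $\ev_f$ as counit. By base change and the projection formula, both triangle composites are induced by tensoring with $\ev_f\circ f^*u$ in $\D(X)$. So they are identities, and $\nu_f$ is invertible.

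In (2), the map $\gamma$ gives
\[
\id\cong p_{2!}(\Delta_!1\otimes p_1^*-)\to f^*W^{-1}\otimes p_{2!}p_1^*\cong f^*f_\sharp,
\]
and $t$ gives $f_\sharp f^*\to\id$. The triangle composites are induced by tensoring with the two maps in the statement, so they are invertible. The resulting maps between $\Map(M,f^*N)$ and $\Map(f_\sharp M,N)$ then have invertible composites in both orders, so both are equivalences. Pullbacks and morphisms of formalisms carry $(W,t,\gamma)$ to data of the same kind, and the counit is $\D(Y)$-linear. This gives the last assertion.
\end{proof}

\section{Cohomologically proper morphisms}\label{sec:proper}

Let $\D$ be a local six-functor formalism. For a section $x$ of $\A^1_S$, let $c_x:\LL=[\A^1]\to1$ be the restriction to $x$. Put $c=c_0$.

\begin{lemma}\label{lem:c}
If $\D$ is connected, then $c^{\otimes n}=0$ for some $n\geq1$.
\end{lemma}

\begin{proof}
For a section $x$ of $\PP^1$, the composite $x^*\circ\nu_p:p_!1\to1$ is the pullback of $\ev_p$ along $x$. This is the restriction to $x$. For $x=\infty$ it vanishes on $[\A^1]$. Hence $c$ is the composite
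\[
\LL\to p_!1\xrightarrow{\nu_p}p_*1\xrightarrow{0^*-\infty^*}1.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:projective}
If $c^{\otimes n}=0$, then $q:P=\PP^r_S\to S$ is cohomologically proper for every $r$.
\end{proposition}

\begin{proof}
Let $N=n(r+1)$. Let $V\to P$ be the total space of $\mathcal O(-1)^{\oplus N}$, and let $V^\circ$ be the complement of its zero section.

\emph{Step 1: the restriction $[V]\to1$ to the zero section vanishes in $\D(P)$.} Consider a complementary pair $(i,j)$ and maps $a:M\to1$ and $a':M'\to1$ with $j^*a=0$ and $i^*a'=0$. Then $a$ factors through $i_!i^*M$, and $a'$ factors through $j_!1$. So $a\otimes a'$ factors through $i_!i^*M\otimes j_!1=0$.

Let $b$ be the restriction to the zero section for $\mathcal O(-1)$. The map in question is $b^{\otimes N}$. Over $\A^r\subseteq\PP^r$ the bundle is trivial, so $b^{\otimes n}$ vanishes there. This settles the case $r=0$. For $r>0$, the map $b^{\otimes nr}$ vanishes on the complement $\PP^{r-1}$ by induction. Hence $b^{\otimes N}=0$.

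It follows that the boundary map $\beta:1\to\Sigma[V^\circ]$ of the sequence $[V^\circ]\to[V]\to1$ has a retraction $\rho$.

\emph{Step 2: $\beta$ has compact support.} Let $C$ be the $S$-scheme of $(r+1)\times N$ matrices whose $2\times2$ minors vanish. Let $C^\circ$ be the complement of the zero matrix. Then $V$ is the closed subscheme of $C\times_SP$ of pairs $(A,\ell)$ such that the columns of $A$ lie in $\ell$. Where an entry of $A$ is invertible, its column spans $\ell$ and all other columns are multiples of it. So the projection $V^\circ\to C^\circ$ is an isomorphism. The sequence $[C^\circ]\to[C]\to1$ in $\D(S)$ therefore has a boundary map
\[
\partial:1\to\Sigma[C^\circ]=q_!\Sigma[V^\circ].
\]
Restriction to $V\subseteq C\times_SP$ is a morphism in $\Imm(P)$ between the squares of Lemma \ref{lem:scissors}. It gives a morphism of cofibre sequences in $\D(P)$:
\[
\begin{array}{ccccc}
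{[C^\circ\times_SP]}&\longrightarrow&[C\times_SP]&\longrightarrow&1\\
\downarrow&&\downarrow&&\|\\
{[V^\circ]}&\longrightarrow&[V]&\longrightarrow&1.
\end{array}
\]
The left vertical map is the restriction to the graph of $C^\circ\cong V^\circ\to P$, so it is $\ev_q$. Comparing boundary maps gives $\ev_q\circ q^*\partial=\beta$.

\emph{Step 3.} Put $u=q_!(\rho)\circ\partial:1\to q_!1$. By naturality of $\ev_q$,
\[
\ev_q\circ q^*u=\rho\circ\ev_q\circ q^*\partial=\rho\circ\beta=\id.
\]
Now apply Lemma \ref{lem:criteria}(1).
\end{proof}

\begin{theorem}\label{thm:proper}
Let $\D$ be a local six-functor formalism. If $\D$ is connected, or more generally if a tensor power of $c$ vanishes, then $\D$ is Nagata.
\end{theorem}

\begin{proof}
Lemma \ref{lem:local} deals with open and closed immersions. By Lemma \ref{lem:c}, Proposition \ref{prop:projective} and base change, every closed subscheme of $\PP^r_Y$ is cohomologically proper over $Y$.

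Let $f:X\to Y$ be proper, with $X$ non-empty. By noetherian induction we may assume that every closed subscheme of $X$ other than $X$ is cohomologically proper over $Y$. Chow's lemma gives a closed subscheme $X'\subseteq\PP^r_Y$ and a $Y$-morphism $g:X'\to X$ that is an isomorphism over a dense open $U$. Let $i$ be a closed complement of $U$. Since $X'$ is also closed in $\PP^r_X$, the morphisms $g$, $fg$, $i$ and $fi$ are all cohomologically proper. So $\nu_f$ is invertible on the images of $g_!$ and $i_!$.

The cofibre of $1\to g_*1\cong g_!1$ vanishes on $U$, so it lies in the image of $i_!$. Hence $\nu_f$ is invertible on $1$.
\end{proof}

\subsection{Uniqueness}

We recall \cite[Theorem 3.3]{DK} for schemes. Restriction $\D\mapsto\D^*$ identifies the $\infty$-category of Nagata six-functor formalisms with the following subcategory of $\Fun(\Sch_S^\op,\mathrm{CAlg}(\cat))$. Its objects are the functors with stable closed symmetric monoidal values such that
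\begin{enumerate}
\item[(a)] every $f^*$ has a right adjoint $f_*$;
\item[(b)] for proper $f$, the functor $f_*$ has a right adjoint and satisfies base change and the projection formula;
\item[(c)] for an open immersion $j$, the functor $j^*$ has a left adjoint $j_\sharp$, which satisfies base change and the projection formula and commutes with proper direct images in cartesian squares.
\end{enumerate}
Its morphisms are the transformations that commute with the functors $j_\sharp$ and with proper direct images.

\begin{theorem}\label{thm:unique}
Let $\D^*$ be a functor with stable closed symmetric monoidal values that satisfies \textup{(a)} and is local and connected. The anima of six-functor formalisms extending $\D^*$ is contractible if \textup{(b)} holds, and is empty otherwise.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:proper}, every extension is Nagata. The subcategory above contains all equivalences between its objects. So the anima of extensions is contractible if (b) and (c) hold, and is empty otherwise.

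It remains to deduce (c) from (b). Since $\D^*$ is local, the fibre of $j_*\to i_*i^*j_*$ is a left adjoint $j_\sharp$ of $j^*$, with $j^*j_\sharp\cong\id$ and $i^*j_\sharp=0$. Each comparison map in (c) is invertible over the relevant open subscheme. Over its closed complement, source and target vanish. For the comparison with proper direct images, these two claims use the base change in (b).
\end{proof}

\begin{example}
Over an algebraically closed field, let $\D^*(X)$ be the derived $\infty$-category of \'etale sheaves of $\mathbb Q$-vector spaces. Normal schemes have no higher cohomology with coefficients in $\mathbb Q$, so this local functor is connected. A nodal cubic has $H^1=\mathbb Q$. So proper base change fails for a family of cubics with smooth total space and a nodal fibre. By Theorem \ref{thm:unique}, no choice of functors $f_!$ extends $\D^*$ to a six-functor formalism.
\end{example}

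\section{Comparison to coefficient systems}\label{sec:coeff}

A local $\D^*$ with internal homs and direct images is a \emph{coefficient system} \cite[Definition 7.5]{DG} if it has three further properties:
\begin{itemize}
\item for smooth $f$, the functor $f^*$ has a left adjoint $f_\sharp$ satisfying base change and the projection formula;
\item over every base, $\pi^*$ is fully faithful;
\item over every base, $\pi_\sharp i_*$ is an equivalence, where $i$ is the zero section of $\A^1$.
\end{itemize}
Morphisms of coefficient systems are required to commute with the functors $f_\sharp$.

In this section $\D$ is a local six-functor formalism in which $\LL$ is invertible. We do not assume that it is connected. We write $i$ for the zero section of $\A^1$ and $j:\Gm\to\A^1$ for its complement.

Let $\kappa:\LL\to p_!1$ be induced by $\A^1\subseteq\PP^1$. Consider the map
\[
h=\ev_p\circ p^*\kappa:\LL\to1\qquad\text{in }\D(\PP^1).
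\]
It is the composite $[\A^1\times\PP^1]\to[\A^1]\to[\PP^1]$ of the restriction to the graph and the open immersion. Let $A'=\PP^1\setminus\{0\}$.

\begin{lemma}\label{lem:czero}
We have $c=0$.
\end{lemma}

\begin{proof}
Identify $A'$ with $\A^1$ using the inverse $z$ of the standard coordinate. Then $h|_{A'}$ is a composite
\[
\LL\xrightarrow{h'}j_!1\to1.
\]
Over $\Gm$, multiplication by $z$ is an automorphism of $\A^1$ that carries the section $1/z$ to the section $1$. So $j^*h=c_1\circ\mu$ for an automorphism $\mu$ of $\LL$ over $\Gm$. As $\LL$ is invertible, $\mu$ is multiplication by an automorphism $\lambda$ of $1\in\D(\Gm)$. Let $H$ be the composite
\[
\LL\xrightarrow{h'}j_!1\xrightarrow{j_!\lambda^{-1}}j_!1\to1.
\]
Then $j^*H=c_1$ and $i^*H=0$. So $c_1-H$ vanishes on $\Gm$, and it factors through a map $\sigma:i_!\LL\to1$ with $i^*\sigma=c_1$.

Put $\theta=\pi_!\sigma:\LL\to\LL$. For a section $x$, the restriction $\pi_!M\to x^*M$ is natural in $M$. Applying this to $\sigma$ gives
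\[
c_0\theta=c_1,\qquad c_1\theta=0.
\]
Translation gives an automorphism $\tau$ of $\LL$ with $c_1=c_0\tau$. Endomorphisms of an invertible object commute, so
\[
c_1\tau=c_0\theta\tau=c_0\tau\theta=c_1\theta=0.
\]
Hence $c_1=0$ and $c_0=0$.
\end{proof}

By Theorem \ref{thm:proper}, $\D$ is Nagata. We use this to construct the class of a point in the affine line.

\begin{lemma}\label{lem:gysin}
There is a map $s:i_!\LL\to1$ in $\D(\A^1)$ with $\pi_!s=\id_\LL$.
\end{lemma}

\begin{proof}
We have $p^*\dashv p_!$ with counit $\ev_p$. Let $u:1\to p_!1$ be the unit, and let $r_x:p_!1\to1$ be the restriction to a section $x$. Pulling back $\ev_p\circ p^*u=\id$ along $x$ gives $r_xu=\id$. So $\kappa$ is a split monomorphism, and $p_!1=1\oplus[A']$ with projection $r_0$ to the first summand.

Restrict $\ev_p:p^*p_!1\to1$ to $A'$. On the summand $1$ it is the identity. On the summand $[A']$ it is the restriction $[A'\times A']\to[A']$ to the diagonal. A translation identifies this map with the pullback of $c$, so it vanishes. Thus $\ev_p|_{A'}=r_0$, and $h|_{A'}=r_0\kappa=c=0$.

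It follows that $h$ factors through a map $\bar s:\bar\imath_!\LL\to1$, where $\bar\imath$ is the zero section of $\PP^1$. The adjoint of $h$ is $\kappa$. The adjoint of $p^*\LL\to\bar\imath_!\LL$ is $\LL\otimes r_0u=\id$. Hence $p_!\bar s=\kappa$.

Let $s=\bar s|_{\A^1}$. The source of $\bar s$ is extended by zero from $\A^1$, so $\kappa\circ\pi_!s=p_!\bar s=\kappa$. As $\kappa$ is a split monomorphism, $\pi_!s=\id$.
\end{proof}

\begin{theorem}\label{thm:motivic}
A local six-functor formalism $\D$ in which $\LL$ is invertible is Nagata, and $\D^*$ is a coefficient system. Every morphism between two such formalisms restricts to a morphism of coefficient systems.
\end{theorem}

\begin{proof}
We have already seen that $\D$ is Nagata.

\emph{Step 1: the affine line.} Apply Lemma \ref{lem:criteria}(2) to $\pi$, with $W=\LL$, $t=\id$ and $\gamma=d^*s$, where $d:\A^2\to\A^1$ is subtraction. For $a=1,2$ the map $(d,p_a)$ is an automorphism of $\A^2$. So $p_{a!}\gamma$ is isomorphic to a pullback of $\pi_!s$, and is invertible.

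Hence, over every base, $\pi^*$ has the left adjoint $\pi_\sharp=\LL^{-1}\otimes\pi_!$. The counit is invertible, so $\pi^*$ is fully faithful. Moreover $\pi_\sharp i_*=\LL^{-1}\otimes-$ is an equivalence.

We record one consequence. By this adjunction, over every base, $\pi_!$ induces a bijection from maps $i_!\LL\to1$ to endomorphisms of $\LL$. Work over $\Gm$ with coordinate $\lambda$, and let $x$ be the coordinate of $\A^1$. Both $x^*s$ and $(\lambda x)^*s$ become invertible under $\pi_!$. So there is an automorphism $\chi$ of $\LL$ over $\Gm$ with
\begin{equation}\label{eq:scale}
(\lambda x)^*s=x^*s\circ i_!\chi.
\end{equation}

\emph{Step 2: standard \'etale morphisms.} Let $U\subseteq\A^1_Y$ be open, with structure map $g:U\to Y$. Let $F:U\to\A^1$ be a function with zero scheme $X$. Define in $\D(Y)$ the map
\[
t_{U,F}:\LL\otimes[X]=g_!F^*i_!\LL\xrightarrow{g_!F^*s}[U]\to[\A^1_Y]=\LL.
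\]
It commutes with base change in $Y$. For $U'\subseteq U$ open, its composite with $[X\cap U']\to[X]$ is $t_{U',F}$.

Suppose that $Y$ is affine and that $F$ is a polynomial whose derivative is invertible on $U$. Then $f:X\to Y$ is \'etale. We apply Lemma \ref{lem:criteria}(2) with $W=1$, with $t=\LL^{-1}\otimes t_{U,F}$, and with $\gamma$ induced by the open immersion $\Delta$. The two composites to be checked agree by symmetry.

After base change along $f$ there is a tautological root $x_0$, and $F=(x-x_0)Q$ with $Q(x_0)$ invertible. Let $U'\subseteq U\times_YX$ be the locus where $Q$ is invertible. The zero scheme of $F$ in $U'$ is the diagonal, so the composite to be checked is $\LL^{-1}\otimes t_{U',F}$.

Pull back \eqref{eq:scale} along $(x-x_0,Q):U'\to\A^1\times\Gm$. This shows that $t_{U',F}$ differs by an automorphism from $t_{U',x-x_0}=t_{\A^1_X,x-x_0}$. By translation, the latter is isomorphic to a pullback of $\pi_!s$, so it is invertible.

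\emph{Step 3: smooth morphisms.} Let $f:X\to Y$ be smooth. There is a finite open cover $j_a:X_a\to X$ such that each $fj_a$ is a composite of open immersions and of morphisms treated in Steps 1 and 2. So each $(fj_a)_\sharp$ exists, satisfies base change and the projection formula, and commutes with morphisms of formalisms.

By localisation, every object of $\D(X)$ is a finite iterated extension of objects $j_{a!}M$. The left adjoint of $f^*$ is defined on $j_{a!}M$, with value $(fj_a)_\sharp M$. Its domain of definition is a stable subcategory, so it is defined everywhere. The comparison maps for base change, for the projection formula and for morphisms of formalisms are invertible on the objects $j_{a!}M$, and hence on all objects.
\end{proof}

The formalism $\SH$ is presentable and local, and its Lefschetz object is invertible \cite{Ayo,CD}; see also \cite[\S3.1]{DK}.

\begin{corollary}\label{cor:initial}
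The formalism $\SH$ is initial among presentable local six-functor formalisms in which $\LL$ is invertible.
\end{corollary}

\begin{proof}
Let $\D$ be such a formalism. Both $\SH$ and $\D$ are Nagata. By \cite[Theorem 3.3]{DK}, the anima of morphisms $\SH\to\D$ is that of colimit-preserving transformations $\SH^*\to\D^*$ which commute with the functors $j_\sharp$ and with proper direct images.

Every such transformation is a morphism of coefficient systems, by Theorem \ref{thm:motivic}. Conversely, every morphism of coefficient systems commutes with proper direct images \cite[Proposition 5.21]{Dre}. Finally, $\SH^*$ is initial among cocomplete coefficient systems and colimit-preserving morphisms \cite[Theorem 7.14]{DG}.
\end{proof}

\section{Relation to the Grothendieck ring of varieties}\label{sec:scissors}

We now construct the initial object of Corollary \ref{cor:initial} by generators and relations.

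\begin{definition}
Let $\Sc(X)\subseteq\Fun(\Imm(X)^\op,\mathrm{Sp})$ be the full subcategory of functors $F$ such that $F(\emptyset)=0$ and such that
\[
F(Z)\to F(Y)\to F(Y\setminus Z)
\]
is a fibre sequence for every closed subscheme $Z\subseteq Y$.
\end{definition}

Equivalently, $\Sc(X)$ is the quotient of $\Fun(\Imm(X)^\op,\mathrm{Sp})$ by a localising subcategory $\mathcal N(X)$. This subcategory is generated by the object represented by $\emptyset$ and by the total cofibres of the squares in Lemma \ref{lem:scissors}.

Taking presheaves of spectra is a symmetric monoidal functor from small $\infty$-categories to $\PrL$. It therefore turns $\Imm$ into a presentable formalism. The generators of the $\mathcal N(X)$ are preserved by $f^*$, by $f_!$ and by products with schemes. The quotient functor $(\mathcal A,\mathcal N)\mapsto\mathcal A/\mathcal N$ is a symmetric monoidal left adjoint of $\mathcal A\mapsto(\mathcal A,0)$. Hence $\Sc$ is a presentable formalism. A morphism from $\Sc$ to a presentable formalism $\D$ is a morphism $\Imm\to\D$ that sends $\emptyset$ to $0$ and the above squares to pushouts.

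We next invert $\LL$. By \cite[\S2.1]{Rob}, there is a commutative $\Sc(S)$-algebra $\Sc(S)[\LL^{-1}]$ in $\PrL$ whose modules form the full subcategory of $\Sc(S)$-modules on which $\LL$ acts invertibly. The functor $\Sc$ lifts to a lax symmetric monoidal functor to $\Sc(S)$-modules. So we obtain a presentable formalism
\[
\Sc[\LL^{-1}]:X\mapsto\Sc(X)\otimes_{\Sc(S)}\Sc(S)[\LL^{-1}].
\]
Morphisms out of it are morphisms out of $\Sc$ that make $\LL$ invertible.

\begin{theorem}\label{thm:scissors}
There is a unique equivalence of six-functor formalisms $\Sc[\LL^{-1}]\simeq\SH$.
\end{theorem}

\begin{proof}
In $\Sc[\LL^{-1}]$ the value on $\emptyset$ is zero, and there are cofibre sequences $j_!1\to1\to i_!1$ by construction. So this formalism is local by Lemma \ref{lem:local}. Its Lefschetz object is invertible.

Let $\D$ be any presentable local formalism in which $\LL$ is invertible. By Proposition \ref{prop:imm} there is a unique morphism $\Imm\to\D$. By Lemma \ref{lem:scissors} it factors uniquely through $\Sc[\LL^{-1}]$. So $\Sc[\LL^{-1}]$ has the universal property of Corollary \ref{cor:initial}.
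\end{proof}

Evaluating at $S$ gives Theorem \ref{intro:C}, in the following form.

\begin{corollary}\label{cor:universal}
Let $\mathcal V\in\mathrm{CAlg}(\PrL)$. Restriction along $\Imm(S)\to\SH(S)$ identifies the anima of colimit-preserving symmetric monoidal functors $\SH(S)\to\mathcal V$ with the anima of symmetric monoidal functors $\Gamma:\Imm(S)\to\mathcal V$ satisfying conditions \textup{(1)} and \textup{(2)} of Theorem \ref{intro:C}.\qed
\end{corollary}

In particular, finiteness and duality theorems follow from the K\"unneth formula, the scissors relation and the cohomology of the affine line.

\begin{corollary}
Let $\Gamma$ be as above. Then $\Gamma(Y)$ is dualisable for every smooth proper $S$-scheme $Y$. If $S$ is the spectrum of a field of characteristic zero, then $\Gamma(Y)$ is dualisable for every $Y\in\Imm(S)$.
\end{corollary}

\begin{proof}
For smooth proper $f$, the object $f_!1$ of $\SH(S)$ is dual to $f_\sharp1$ \cite[\S2.4]{CD}. This gives the first claim. The second follows by induction on the dimension, using the scissors relation and resolution of singularities.
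\end{proof}

\section{Outlook}\label{sec:outlook}

We first show that Theorem \ref{thm:proper} needs both of its hypotheses.

\begin{example}
Let $k$ be an infinite field, and let $\D(X)=\Fun(X(k),\mathrm{Sp})$, with $f_!$ given by sums over fibres. This formalism is local but not connected. It is not Nagata, since $\nu_p$ is the map from an infinite sum to an infinite product.
\end{example}

\begin{example}
Over $\mathbb C$, let $\D(X)$ consist of the sheaves of spectra on $X(\mathbb C[\epsilon]/\epsilon^2)$ with its analytic topology, and let $f_!$ be the usual direct image with proper support. This formalism is adapted and connected, and $\LL$ is invertible, but it is not local. It is not Nagata, because $\PP^1$ is sent to the tangent bundle of a $2$-sphere, which is not compact.
\end{example}

For an $\infty$-category $\C$ with finite limits and a three-functor formalism $\D$ on $\Corr(\C)$, let $\mathrm{LZ}_\D$ be the $\infty$-category of kernels. It has the objects of $\C$, and mapping anima $\D(X\times Y)^\simeq$. According to \cite[Conjecture 5.2]{DK}, the symmetric monoidal functors $\Corr(\C)\to\mathrm{LZ}_\D$ under $\C^\op$ are classified by maps to $\D^*$ from a $K$-theory presheaf $T_\C$. If all morphisms of $\C$ are truncated, then $T_\C=0$ by \cite[Theorem 4.14]{DK}. The conjecture then predicts a unique such functor. This can fail.

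\begin{proposition}
There are an $\infty$-category $\C$ with finite limits, all of whose morphisms are $1$-truncated, and a three-functor formalism $\D$ on $\Corr(\C)$, which admit two non-equivalent symmetric monoidal functors $\Corr(\C)\to\mathrm{LZ}_\D$ under $\C^\op$.
\end{proposition}

\begin{proof}
Let $\C$ consist of the perfect complexes over $\mathbb F_2$ with homotopy in degrees $0$ and $1$. Its finite limits are the connective covers of the usual ones. Call a span $X\leftarrow W\to Y$ \emph{reduced} if $\pi_0W\to\pi_0(X\times Y)$ is injective. A non-zero element of the kernel splits off a summand $\mathbb F_2$ of $W$ that maps trivially to $X\times Y$. So the non-reduced spans are exactly the multiples of the scalar $0\leftarrow\mathbb F_2\to0$. They form an ideal for composition and for the tensor product.

Define an ordinary symmetric monoidal category $\mathcal K$ with the objects of $\C$. Its morphisms $X\to Y$ are a zero element and symbols $\pm W$, where $W$ is an isomorphism class of reduced spans. Spans are composed and tensored as usual, signs are multiplied, and non-reduced results are replaced by zero. Let $F:\Corr(\C)\to\mathcal K$ be the evident functor, and put $\D=\mathrm{Hom}_{\mathcal K}(1,F(-))$. Every object of $\Corr(\C)$ is self-dual, so $\mathrm{LZ}_\D=\mathcal K$, with canonical functor $F$.

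Put $d(X)=\dim\pi_1X$, and define
\[
F'(X\leftarrow W\to Y)=(-1)^{d(W)-d(Y)}\,F(X\leftarrow W\to Y).
\]
For a composite span $W''=W\times_YW'$ there is an exact sequence
\[
0\to\pi_1W''\to\pi_1W\oplus\pi_1W'\to\pi_1Y\to\pi_0W''\to\pi_0W\oplus\pi_0W'.
\]
If $W''$ is reduced, the last map is injective, so $d(W'')=d(W)+d(W')-d(Y)$. Otherwise the composite is zero in $\mathcal K$. Hence $F'$ is a functor. It is symmetric monoidal, and it agrees with $F$ on $\C^\op$.

An equivalence between $F$ and $F'$ under $\C^\op$ would be the identity on every object. But $F$ and $F'$ differ on the reduced span $0\leftarrow\mathbb F_2[1]\to0$.
\end{proof}

We end with two questions that our methods do not settle.

\begin{question}
Is a local six-functor formalism on schemes determined by $\D^*$ even when it is not connected?
\end{question}

\begin{question}
On derived schemes, closed immersions are not monomorphisms, and the proof of Lemma \ref{lem:local} does not apply. Do any two six-functor formalisms on derived schemes with the same local connected $\D^*$ differ by a twist in the sense of \cite[\S4]{DK}?
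\end{question}

\end{document}
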